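\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\renewcommand{\thesubsection}{\Alph{subsection}}
\theoremstyle{plain}
\newtheorem{thmmain}{Theorem}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prp}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{rem*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\aff}{aff}

\title{A universality theorem for extension complexity\\ and the Cartesian product conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

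\begin{document}
\maketitle

\begin{abstract}
We show that the nonnegative rank of any nonnegative rational matrix equals, up to an explicit additive term, the extension complexity of a rational polytope of polynomial size. It follows that computing extension complexity is $\exists\R$-complete, and that the smallest extended formulations of a rational polytope can require any prescribed real algebraic number. The same construction gives a polytope $P$ with $\xc(P\times P)<2\xc(P)$. Hence extension complexity is not additive under Cartesian products, contrary to a standing conjecture.
\end{abstract}

We adapt the method that Adiprasito and Padrol \cite{AP} used for projectively unique polytopes, and obtain a universality theorem for extension complexity.

\begin{thmmain}\label{thm:univ}
Let $M$ be a nonnegative rational $m\times n$ matrix with a zero in every row. There is a rational polytope $P(M)$ of dimension $2n+34m-1$, with $2n+43m$ facets, such that
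\[\xc_\F(P(M))=2n+42m+\rk_\F(M)\qquad\text{for every subfield }\F\subseteq\R.\]
The vertices and the facets of $P(M)$ can be listed in polynomial time.
\end{thmmain}

An \emph{extended formulation} of a polytope $P$ over $\F$ is a system of linear equations and inequalities, with coefficients in $\F$, whose real solution set is mapped onto $P$ by a coordinate projection. We write $\xc_\F(P)$ for the least number of inequalities in such a system; $\xc(P):=\xc_\R(P)$ is the \emph{extension complexity} of $P$. The \emph{nonnegative rank} $\rk_\F(M)$ is the least number of nonnegative rank-one matrices over $\F$ with sum $M$. The hypothesis on zeros is harmless, since appending a zero column does not change $\rk_\F(M)$.

Yannakakis \cite{Yan} showed that $\xc(P)$ is the nonnegative rank of the slack matrix of $P$. For arbitrary matrices, computing the nonnegative rank is NP-hard by Vavasis \cite{Vav} and $\exists\R$-complete by Shitov \cite{ShiU}; see also \cite{DHM}. Moreover $\rk_\Q$ can exceed $\rk_\R$ \cite{CKM,ShiU}, which answered a question of Cohen and Rothblum \cite{CR}. Slack matrices form a very restricted class \cite{GGK}, and these results do not cover it. To our knowledge, neither NP-hardness nor dependence on the field had been established for extension complexity. Theorem~\ref{thm:univ} gives both in a strong form.

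\begin{thmmain}\label{thm:hard}
\begin{enumerate}
\item[\rm(i)] Given an integer $k$ and a rational polytope $P$, described by both its vertices and its facets, it is $\exists\R$-complete, and hence NP-hard, to decide whether $\xc(P)\le k$.
\item[\rm(ii)] For every real algebraic number $\zeta$ there is a rational polytope $P$ such that, for all subfields $\F\subseteq\R$, we have $\xc_\F(P)=\xc(P)$ if and only if $\zeta\in\F$.
\end{enumerate}
\end{thmmain}

\begin{rem*}
Part (ii) cannot be extended to transcendental numbers. By Tarski's transfer principle, every rational polytope has a smallest extended formulation with real algebraic coefficients.
\end{rem*}

\begin{rem*}
Chistikov et al.\ \cite{CKM} found a rational $6\times11$ matrix with $\rk_\R=5$ and $\rk_\Q=6$. After appending a zero column, Theorem~\ref{thm:univ} turns it into a rational $227$-polytope with $\xc=281$ and $\xc_\Q=282$.
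\end{rem*}

The proofs follow the plan of \cite{AP}, which builds on \cite{AZ}. There, the given data are surrounded by auxiliary points that encode them through von Staudt constructions. A Lawrence extension then replaces each auxiliary point by two vertices in a new dimension, so that a statement about configurations becomes a statement about polytopes. We surround a matrix by auxiliary \emph{facets}, and replace each of them by two facets in a new dimension. The main observation, Lemma~\ref{lem:wedge}, is that this erases the corresponding row of the slack matrix at a cost of exactly two inequalities.

The second part of the paper concerns Cartesian products. Writing two extended formulations side by side shows that $\xc(P\times Q)\le\xc(P)+\xc(Q)$, and it has been conjectured that nothing better is possible.

\begin{conjecture*}[cf.\ \cite{GPS,TWZ}]
All polytopes $P$ and $Q$ of positive dimension satisfy $\xc(P\times Q)=\xc(P)+\xc(Q)$.
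\end{conjecture*}

Tiwary, Weltge and Zenklusen \cite{TWZ} proved this when one factor is a pyramid. We proceed as \cite{AP} does with Shephard's conjecture: we find a counterexample in a more flexible setting, here that of matrices, and let universality carry it over to polytopes.

\begin{thmmain}\label{thm:prod}
There is a rational polytope $P$ with $\xc(P)=2270$ and $\xc(P\times P)\le4539<2\xc(P)$.
\end{thmmain}

We do not know whether $\xc(P)+\xc(Q)-\xc(P\times Q)$ can be arbitrarily large, or whether Theorem~\ref{thm:hard} holds in some fixed dimension.

\setcounter{subsection}{20}
\subsection{Universality of extension complexity}

\subsubsection*{Slack matrices, nonnegative rank and wedges}

Throughout, $\F$ is a subfield of $\R$, and the letter $\e$ denotes unit vectors. A \emph{decomposition} of a matrix $A$ writes it as a sum of nonnegative rank-one matrices over $\F$. The support of each summand is a \emph{rectangle}, that is, a set of rows times a set of columns, contained in the support of $A$. Equivalently, $\rk_\F(A)$ is the least number of nonnegative vectors over $\F$ whose nonnegative $\F$-combinations include all columns of $A$.

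\begin{definition}[Slack matrix]
Let $Q$ be a rational polytope of positive dimension, and choose a rational inequality $\ell\ge0$ for each facet. The \emph{slack matrix} $S$ of $Q$ has a row for each facet $\ell$, a column for each vertex $v$, and entries $\ell(v)$. For a set $J$ of facets, $S[J]$ is the submatrix formed by the rows in $J$.
\end{definition}

\begin{prp}[Yannakakis \cite{Yan}]\label{prp:yan}
In this situation, $\xc_\F(Q)=\rk_\F(S)$.
\end{prp}

The usual proof works over every $\F$. By linear programming duality, each facet inequality of $Q$ is, modulo the equations of a given extended formulation, a nonnegative $\F$-combination of its inequalities. Evaluating at lifts of the vertices with coordinates in $\F$ decomposes $S$. Conversely, a nonnegative factorization $S=UW$ gives $Q=\{x\in\aff Q:(\ell(x))_\ell=Uz\text{ for some }z\ge0\}$.

We will make repeated use of the slack matrix of the square,
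\[T:=\begin{pmatrix}1&0&0&1\\1&1&0&0\\0&1&1&0\\0&0&1&1\end{pmatrix}.\]
Its first and third columns add up to the all-ones vector, and so do its second and fourth. The same holds for its rows. The next two facts are standard.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[\rm(i)] $\rk_\F\left(\begin{smallmatrix}A&0\\B&D\end{smallmatrix}\right)\ge\rk_\F(A)+\rk_\F(D)$.
\item[\rm(ii)] A decomposition of $T$ has at least four summands. If it has exactly four, these are the four rows of $T$ or the four columns of $T$, padded with zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A rectangle that meets both diagonal blocks also meets the zero block.

(ii) The eight ones of $T$ form a cycle in which consecutive entries alternately share a row and a column. A rectangle in the support consists of one entry or of two consecutive entries. So four rectangles are needed, and four must split the cycle into consecutive pairs. There are only two ways to do so.
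\end{proof}

\begin{definition}[Wedge, cf.\ \cite{KW}]
The \emph{wedge} of $Q$ over the facet $\ell$ is the polytope
\[Q':=\{(x,t):x\in Q,\ 0\le t\le\ell(x)\}.\]
Its vertices are the points $(v,0)$ and $(v,\ell(v))$, for $v$ a vertex of $Q$. Its facets are given by the two \emph{new} inequalities $t\ge0$ and $\ell-t\ge0$ and by the facet inequalities of $Q$ other than $\ell\ge0$.
\end{definition}

\begin{lemma}\label{lem:wedge}
Let $S$ and $S'$ be the slack matrices of $Q$ and of its wedge over $\ell$. Let $J$ be a set of facets of $Q$ with $\ell\notin J$, and let $J'$ consist of $J$ and the two new facets. Then
\[\rk_\F(S'[J'])=\rk_\F(S[J])+2.\]
\end{lemma}

\begin{proof}
Put $A:=S[J]$, and regard $\ell$ as a row of $S$. Up to repeating and reordering columns,
\[S'[J']=\begin{pmatrix}A&A\\ \ell&0\\0&\ell\end{pmatrix},\]
which shows ``$\le$''. For the converse, take a decomposition of this matrix. Let $G_1$ and $G_2$ be the sets of summands that are nonzero in the rows $(\ell,0)$ and $(0,\ell)$, respectively, and let $G_0$ contain the others. Summands in $G_1$ vanish on the right half of the matrix, and summands in $G_2$ vanish on the left half. So $G_1$ and $G_2$ are disjoint, and both are nonempty. The right copy of $A$ is decomposed by $G_0\cup G_2$, and we are done if $\#G_1\ge2$.

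Suppose that $G_1$ consists of one summand. All rows of this summand are then multiples of $(\ell,0)$. For each $q\in J$, some vertex of $Q$ lies on the facet $q$ but not on the facet $\ell$. Hence the multiple in row $q$ is zero. So $G_0$ alone decomposes the left copy of $A$, and again there are at least $\rk_\F(A)+2$ summands.
\end{proof}

\begin{cor}\label{cor:wedge}
Let $J$ be a set of facets of $Q$. Let $P$ be obtained from $Q$ by wedging successively over each of the $h$ facets not in $J$. Then $\xc_\F(P)=2h+\rk_\F(S[J])$.
\end{cor}

\begin{proof}
Let $J_s$ consist of $J$ and the $2s$ new facets of the first $s$ wedges. By Lemma~\ref{lem:wedge}, each wedge raises the nonnegative rank of the rows $J_s$ by two. Since $J_h$ is the set of all facets of $P$, Proposition~\ref{prp:yan} applies.
\end{proof}

\subsubsection*{Turning rows into facets and the proof of Theorem~\ref{thm:univ}}

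Fix $M$ as in Theorem~\ref{thm:univ}. After scaling, we may assume that it is an integer matrix. Let $\mu$ be its largest entry, and put $L:=2\mu+4$. In view of Corollary~\ref{cor:wedge}, we need a polytope in which a set of facets carries the nonnegative rank of $M$. To keep the number of vertices small after wedging, each vertex should lie on all but two of the remaining facets.

Let $\Gamma$ be the bipartite graph formed by two disjoint $4$-cycles and one edge joining them, called the \emph{bridge}. Take $m$ disjoint copies of $\Gamma$, one for each row of $M$. The resulting graph has a set $V$ of $8m$ nodes and a set $E$ of $9m$ edges. We use the following vectors in $\R^E$.
\begin{itemize}
\item For $w\in V$, the vector $a_w$ is the indicator of the edges at $w$.
\item For $1\le j\le n$, the vector $y_j$ has entry $M_{ij}$ on the $i$-th bridge and vanishes on all $4$-cycles.
\item For $e\in E$, choose an endpoint $u(e)$ of $e$ and an index $j(e)$ with $y_{j(e)}(e)=0$. Such an index exists because every row of $M$ has a zero. Put
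\[z_e:=y_{j(e)}-a_{u(e)}+L\sum_{w\notin e}a_w.\]
\end{itemize}
Every edge other than $e$ has an endpoint outside $e$, so
\begin{equation}\label{eq:z}
z_e(e)=-1,\qquad z_e(e')\ge L-1\quad\text{for }e'\ne e.
\end{equation}
Let $C$ be the integer matrix with the $N:=n+17m$ columns $y_j$, $y_1+a_w$ and $z_e$, regarded as an indexed family. The columns $y_j$ and $y_1+a_w$ are called \emph{ordinary}; they are nonnegative. Finally, set
\[K:=\conv\{y_1,\dots,y_n\}+\cone\{a_w:w\in V\}\subseteq\R^E_{\ge0}.\]

\begin{lemma}\label{lem:cross}
If $e\in E$ and $g$ is a column of $C$ with $g(e)>0$, then $\dfrac{g+g(e)z_e}{1+g(e)}\in K$.
\end{lemma}

\begin{proof}
Call $\pi\in\R^V$ a \emph{potential} for the vector $\sum_w\pi(w)a_w$. Alternating values $\pm1$ on one $4$-cycle form a potential for the unit vector of the adjacent bridge. Hence every difference $y_j-y_{j'}$ has a potential with $\|\pi\|_\infty\le\mu$. It follows that $g-y_{j(e)}$ has a potential with $\|\pi\|_\infty\le\mu+1$ if $g$ is ordinary, and with $\|\pi\|_\infty\le\mu+L$ otherwise.

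The graph is bipartite, so we may add a constant to $\pi$ on one colour class and subtract it on the other. In this way we make $\pi$ vanish at the endpoint of $e$ other than $u(e)$, at most doubling $\|\pi\|_\infty$. Evaluating at $e$ now gives $\pi(u(e))=g(e)$, and therefore
\[g+g(e)z_e=(1+g(e))\,y_{j(e)}+\sum_{w\notin e}\big(\pi(w)+L\,g(e)\big)\,a_w.\]
It remains to check that the coefficients in the sum are nonnegative. If $g$ is ordinary, then $L\,g(e)\ge L\ge2(\mu+1)$. Otherwise $g(e)\ge L-1\ge3$ by \eqref{eq:z}, so $L\,g(e)\ge3L\ge2(\mu+L)$.
\end{proof}

We index the coordinates of $\R^N$ by the columns of $C$, and truncate the standard simplex as follows:
\[Q:=\Big\{\lambda\in\R^N:\ \lambda\ge0,\ \sum_g\lambda(g)=1,\ C\lambda\ge0\Big\}.\]

\begin{prp}\label{prp:Q}
The polytope $Q$ has dimension $N-1$, and its $N+9m$ inequalities define distinct facets. Its vertices are the points
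\[\e_g\quad(g\text{ ordinary})\qquad\text{and}\qquad\frac{\e_g+g(e)\,\e_{z_e}}{1+g(e)}\quad(e\in E,\ g(e)>0).\]
Moreover, $C\lambda\in K$ for all $\lambda\in Q$.
\end{prp}

\begin{proof}
Give weight $1$ to the columns $y_1+a_w$ and a small positive weight to all other columns. After normalizing the sum, this point satisfies all inequalities strictly, so $\dim Q=N-1$.

No inequality is redundant. By \eqref{eq:z}, the point $\e_{z_e}$ violates only $(C\lambda)(e)\ge0$. To violate only $\lambda(g)\ge0$, give weight $-1$ to $g$ and a large weight to every column $y_1+a_w$ other than $g$, and normalize. This works because every edge has two endpoints.

The matrix $C$ maps the listed points into $K$, by Lemma~\ref{lem:cross} for those of the second kind. So they lie in $Q$. Each is a vertex of the simplex or an endpoint of the intersection of $Q$ with an edge of the simplex, and hence a vertex of $Q$.

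Conversely, let $\lambda$ be a vertex of $Q$. If all coordinates $\lambda(z_e)$ vanish, then $\lambda$ is a convex combination of the points $\e_g$ with $g$ ordinary, and so is one of them. Otherwise choose $e$ with $\lambda(z_e)$ maximal. For $e'\ne e$, \eqref{eq:z} gives
\[(C\lambda)(e')\ge(L-1)\lambda(z_e)-\lambda(z_{e'})>0.\]
Thus $\lambda$ is a vertex of the intersection of the simplex with the single halfspace $(C\lambda)(e)\ge0$. This halfspace does not contain $\e_{z_e}$, and $\lambda(z_e)>0$. So $\lambda$ is the point where its boundary crosses a segment $[\e_{z_e},\e_g]$ with $g(e)>0$, as claimed.

The last assertion holds at all vertices, and $K$ is convex.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $S$ be the slack matrix of $Q$, and identify $E$ with the set of facets given by $C\lambda\ge0$. Then $\rk_\F(S[E])=8m+\rk_\F(M)$.
\end{lemma}

\begin{proof}
The columns of $S[E]$ are rational points of $K$, and so are nonnegative rational combinations of the $a_w$ and the $y_j$. The $y_j$ in turn are generated by $\rk_\F(M)$ nonnegative vectors over $\F$. This proves ``$\le$''.

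Among the columns of $S[E]$ are all $y_1+a_w$ and all $y_j$. List the edges of the $4$-cycles first and the bridges last. For a suitable ordering, these columns form the matrix
\[\begin{pmatrix}T\oplus\dots\oplus T&0\\ *&M\end{pmatrix}\]
with $2m$ copies of $T$. Now ``$\ge$'' follows from Lemma~\ref{lem:basic}.
\end{proof}

\paragraph*{Conclusion of proof}
\begin{proof}[\bf Proof of Theorem~\ref{thm:univ}]
Wedging $Q$ over its $N$ facets $\lambda(g)\ge0$ yields, up to a change of coordinates,
\[P(M):=\{(\lambda',\lambda'')\in\R^N\times\R^N:\ \lambda'\ge0,\ \lambda''\ge0,\ \lambda'+\lambda''\in Q\}.\]
This polytope has dimension $2N-1=2n+34m-1$ and has $2N+9m=2n+43m$ facets. By Corollary~\ref{cor:wedge} and Lemma~\ref{lem:rank},
\[\xc_\F(P(M))=2N+8m+\rk_\F(M)=2n+42m+\rk_\F(M).\]
The vertices of $P(M)$ arise from those of $Q$ by assigning each nonzero coordinate either to $\lambda'$ or to $\lambda''$. By Proposition~\ref{prp:Q}, the polytope $Q$ has at most $N^2$ vertices, each with at most two nonzero coordinates. So $P(M)$ has at most $4N^2$ vertices, and both of its descriptions can be written down in polynomial time.
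\end{proof}

\subsubsection*{Von Staudt constructions and the proof of Theorem~\ref{thm:hard}}

It remains to encode arithmetic in a nonnegative matrix. This was first done by Shitov \cite{ShiU}, and the bordering trick in Lemma~\ref{lem:int} is also his \cite{ShiS}. We give a short proof of the version we need. As in \cite{AP}, it uses von Staudt constructions for the arithmetic and a rational interval to isolate a root.

\begin{definition}[Interval matrices, bounded systems]
An \emph{interval matrix} has in each position a closed interval in $[0,\infty)$ with rational endpoints, possibly a single point. A \emph{selection} over $\F$ picks an element of $\F$ from each interval.

A \emph{bounded system} consists of finitely many variables, each confined to a closed interval with rational endpoints, and of equations of the forms $x+y=z$ and $xy=z$. Rational constants are variables whose interval is a point.
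\end{definition}

\begin{lemma}[cf.\ \cite{ShiS}]\label{lem:int}
Consider an interval matrix in which $\nu$ of the intervals have positive length. One can construct in polynomial time a nonnegative rational matrix $M$, with $4\nu$ additional rows and $4\nu$ additional columns, such that for every $\F$
\[\rk_\F(M)=4\nu+\min\{\rk_\F(A):A\text{ is a selection over }\F\}.\]
\end{lemma}

\begin{proof}
Let $A(x)$ be a nonnegative matrix over $\F$ with a variable entry $x$ in position $(i,j)$. Let $[a,b]$ be the interval of this position, and put $\delta:=b-a>0$. Border $A(b)$ with four new rows and four new columns that meet in a copy of $T$. Put ones in row $i$ of the new columns, put $\delta$ in column $j$ of the first new row, and fill up with zeros. We claim that the resulting matrix $\widehat A$ satisfies
\[\rk_\F(\widehat A)=4+\min\{\rk_\F(A(x)):x\in[a,b]\cap\F\}.\]
The lemma follows by treating the $\nu$ intervals one after another.

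Let $r_1,\dots,r_4$ be the new rows, and let $x=b-t\delta$ with $t\in[0,1]\cap\F$. Subtracting $t(r_1+r_3)+(1-t)(r_2+r_4)$ from row $i$ and deleting the new rows leaves $A(x)$ and four zero columns. This proves ``$\le$''.

Conversely, take a decomposition of $\widehat A$, and let $G$ be the set of summands that are nonzero on $T$. Within the old part of the matrix, they can be nonzero only in position $(i,j)$. So the other summands decompose $A(x)$ for some $x\in[0,b]\cap\F$. If $\#G\ge5$, one further summand turns this into a decomposition of $A(b)$, and we are done.

Otherwise $\#G=4$, and Lemma~\ref{lem:basic}(ii) describes the restrictions of these summands to $T$. A summand $R\in G$ with $R_{ij}>0$ can meet no new row except $r_1$. So there is at most one such summand, and its restriction to $T$ is the first row of $T$. If $c$ is the first new column, then $R_{r_1c}=1$, and hence $R_{ij}=R_{ic}R_{r_1j}\le\delta$. Thus $x\ge a$.
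\end{proof}

\begin{prp}[cf.\ \cite{ShiU}]\label{prp:staudt}
From a bounded system one can compute in polynomial time a nonnegative rational matrix $M$ and an integer $k$ such that, for every $\F$, we have $\rk_\F(M)\ge k$, with equality if and only if the system has a solution in $\F$.
\end{prp}

\begin{proof}
We may assume that the constants $0$ and $1$ are among the variables. Let $B\ge1$ be a rational bound for the absolute values of all interval endpoints. We describe \emph{lines} $f$ and \emph{points} $p$ by vectors in $\R^3$ with unknown coordinates $*$, and say that $p$ lies on $f$ if $\langle f,p\rangle=0$. Take
\begin{itemize}
\item the line $(1,-1,0)$ and, for each variable $x$, lines $v_x=(1,0,*)$ and $h_x=(0,1,*)$, where the negative of the last coordinate of $v_x$ must lie in the interval of $x$;
\item for each ordered pair of variables, a point $p_{xy}=(*,*,1)$ that lies on $v_x$ and $h_y$, and also on $(1,-1,0)$ if the two variables are the same;
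\item for each equation $x+y=z$, a line $(1,1,*)$ through $p_{xy}$ and $p_{z0}$;
\item for each equation $xy=z$, a line $(*,1,0)$ through $p_{1y}$ and $p_{xz}$.
\end{itemize}
If we write $v_x=(1,0,-x)$, the first two items force $h_x=(0,1,-x)$ and $p_{xy}=(x,y,1)$. The last two items then express the equations. So the unknown coordinates can be filled in from $\F$ exactly when the system has a solution in $\F$, and in that case all coordinates lie in $[-B,B]$.

Add the fixed vectors $0,\e_1,\e_2,\e_3$ both to the lines and to the points. All the conditions above, including the values of the fixed vectors, restrict scalar products $\langle f,p\rangle$ to rational intervals $I_{fp}$. We put $I_{fp}=\{0\}$ whenever $f$ or $p$ is the added zero vector, and $I_{fp}=[-3B^2,3B^2]$ where there is no condition. Consider the interval matrix with entries $\Lambda+I_{fp}$, where $\Lambda:=7B^2$.

Suppose that the system has a solution in $\F$. Then $\Lambda+\langle f,p\rangle$ is a selection over $\F$. All points lie in the tetrahedron with vertices $s_0=(-B,-B,-B)$ and $s_l=s_0+6B\e_l$, $l=1,2,3$. In terms of barycentric coordinates $\beta_l$,
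\[\Lambda+\langle f,p\rangle=\sum_{l=0}^3\big(\Lambda+\langle f,s_l\rangle\big)\,\beta_l(p).\]
Since $|\langle f,s_l\rangle|\le7B^2$, this selection has $\rk_\F\le4$.

Now let $A$ be any selection over $\F$, and put $Z_{fp}:=A_{fp}-\Lambda$. The row and the column of $A$ indexed by $0$ are constant and equal to $\Lambda$. So the ordinary rank of $A$ exceeds that of $Z$ by one. Moreover, $Z$ contains an identity matrix in the rows and columns $\e_1,\e_2,\e_3$. Hence $\rk_\F(A)\ge4$. If equality holds, then $Z$ has rank three, and $Z_{fp}=\sum_lZ_{f\e_l}Z_{\e_lp}$. The vectors $(Z_{f\e_l})_l$ and $(Z_{\e_lp})_l$ then satisfy all conditions, so the system has a solution in $\F$.

Lemma~\ref{lem:int} now gives the claim, with $k=4\nu+4$.
\end{proof}

\paragraph*{Conclusion of proof}
\begin{proof}[\bf Proof of Theorem~\ref{thm:hard}]
By Proposition~\ref{prp:staudt} and Theorem~\ref{thm:univ}, every bounded system can be converted in polynomial time into a rational polytope $P$ and an integer $k$ such that $\xc_\F(P)\ge k$ for all $\F$, with equality exactly when the system is solvable in $\F$.

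(i) It is $\exists\R$-complete to decide whether a system of equations of the forms $x=1$, $x+y=z$ and $xy=1$ has a solution with all variables in $[\frac12,2]$; see \cite{AAM}. These are bounded systems, which proves hardness. For membership in $\exists\R$, we may assume that $k$ is less than the number of facets. By Proposition~\ref{prp:yan}, it then suffices to ask for a nonnegative factorization of the slack matrix with inner dimension $k$.

(ii) Let $\psi$ be the minimal polynomial of $\zeta$, and confine a variable $x$ to a rational interval in which $\zeta$ is the only root of $\psi$. Express $\psi(x)=0$ by additions and multiplications, giving large intervals to the intermediate results. This bounded system has a unique real solution, whose coordinates generate $\Q(\zeta)$.
\end{proof}

\setcounter{subsection}{15}
\subsection{Products of polytopes}

This section proves Theorem~\ref{thm:prod}. We first note that the construction of $P(M)$ is compatible with products. For a matrix $M$ with columns $M_1,\dots,M_n$, let $M\boxtimes M$ be the matrix whose columns are all the stacked vectors $(M_j,M_{j'})$.

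\begin{prp}\label{prp:prod}
For $M$ as in Theorem~\ref{thm:univ}, we have
\[\xc(P(M)\times P(M))\le2(2n+42m)+\rk_\R(M\boxtimes M).\]
\end{prp}

\begin{proof}
Let $r:=\rk_\R(M\boxtimes M)$. Since the $y_j$ are the columns of $M$ padded with zeros, there are nonnegative matrices $D_1,D_2\in\R^{E\times r}$ such that every pair $(y_j,y_{j'})$ equals $(D_1\eta,D_2\eta)$ for some $\eta\ge0$. Consider the system in the nonnegative variables $\lambda_s',\lambda_s''\in\R^N$ and $\alpha_s\in\R^V$, for $s=1,2$, and $\eta\in\R^r$, with the equations
\[\sum_g\big(\lambda_s'(g)+\lambda_s''(g)\big)=1,\qquad C(\lambda_s'+\lambda_s'')=\sum_{w\in V}\alpha_s(w)\,a_w+D_s\eta\qquad(s=1,2).\]
It has $4N+16m+r=2(2n+42m)+r$ inequalities. The right-hand sides are nonnegative, so every solution projects into $P(M)\times P(M)$.

Conversely, take a point of $P(M)\times P(M)$. By Proposition~\ref{prp:Q}, both vectors $C(\lambda_s'+\lambda_s'')$ lie in $K$. Together they therefore form a convex combination of pairs $(y_j,y_{j'})$, plus nonnegative multiples of the pairs $(a_w,0)$ and $(0,a_w)$. Hence suitable $\alpha_1$, $\alpha_2$ and $\eta$ exist.
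\end{proof}

So it suffices to find a matrix with a zero in every row and with $\rk_\R(M\boxtimes M)<2\rk_\R(M)$. We will arrange that each column needs one of three special generators and may choose between two of them. A single copy of the matrix must then pay for two special generators. Two copies can share all three, because any two $2$-element subsets of a $3$-element set intersect.

\begin{definition}[The matrix $M^\star$]
The matrix $M^\star$ has $39$ rows: three \emph{special} rows $1,2,3$, and nine \emph{blocks} of four rows each. There are three blocks of each \emph{type} $k\in\{1,2,3\}$.

Let $\gamma$ be a block of type $k$, and let $i<j$ be the two special rows other than $k$. Let $c_{\gamma,1},\dots,c_{\gamma,4}\in\R^{39}$ be the columns of $T$, placed in the rows of $\gamma$. Put
\[b_{\gamma,1}:=c_{\gamma,1}+\e_i,\qquad b_{\gamma,2}:=c_{\gamma,2}+\e_j,\qquad b_{\gamma,3}:=c_{\gamma,3},\qquad b_{\gamma,4}:=c_{\gamma,4},\]
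and
\begin{equation}\label{eq:x}
x_\gamma:=b_{\gamma,1}+b_{\gamma,3}+\e_j=b_{\gamma,2}+b_{\gamma,4}+\e_i.
\end{equation}
Thus $x_\gamma$ is the indicator vector of $\gamma\cup\{i,j\}$. The columns of $M^\star$ are the nine vectors $x_\gamma$ and the $288$ vectors $x_\delta+b_{\gamma,t}$, where $\gamma\ne\delta$ are blocks and $1\le t\le4$.
\end{definition}

Every row of $M^\star$ has a zero in one of the columns $x_\gamma$.

\begin{lemma}\label{lem:upper}
We have $\rk_\R(M^\star)\le38$ and $\rk_\R(M^\star\boxtimes M^\star)\le75$.
\end{lemma}

\begin{proof}
By \eqref{eq:x}, for every column there are two indices $l\in\{1,2,3\}$ for which the column is $\e_l$ plus a sum of vectors $b_{\gamma,t}$. One of these two indices lies in $\{1,2\}$. So the $36$ vectors $b_{\gamma,t}$, together with $\e_1$ and $\e_2$, generate all columns.

Any two columns have such an index in common. So the $72$ vectors $(b_{\gamma,t},0)$ and $(0,b_{\gamma,t})$, together with the three vectors $(\e_l,\e_l)$, generate all columns of $M^\star\boxtimes M^\star$.
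\end{proof}

\begin{lemma}\label{lem:lower}
We have $\rk_\R(M^\star)\ge38$.
\end{lemma}

\begin{proof}
Suppose that every column is written as a nonnegative combination of $r\le37$ nonzero nonnegative vectors, the \emph{generators}. A generator is \emph{used} in a column if its coefficient there is positive, and its support then lies in the support of that column. We may assume that every generator is used somewhere. Each generator then meets at most two blocks.

\medskip\noindent\textbf{Each block has four generators of its own.}
Let $p_\gamma$ count the generators that meet $\gamma$ and no other block, and let $p_{\gamma\delta}$ count those that meet both $\gamma$ and $\delta$. For $\delta\ne\gamma$, the four columns $x_\delta+b_{\gamma,t}$ restrict to $T$ on $\gamma$, and they meet no block other than $\gamma$ and $\delta$. So Lemma~\ref{lem:basic}(ii) gives $p_\gamma+p_{\gamma\delta}\ge4$. With $d_\gamma:=\max\{0,4-p_\gamma\}$, it follows that $p_{\gamma\delta}\ge\frac12(d_\gamma+d_\delta)$. Each block belongs to eight pairs, so
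\[37\ge r\ge\sum_\gamma p_\gamma+\sum_{\{\gamma,\delta\}}p_{\gamma\delta}\ge36-\sum_\gamma d_\gamma+4\sum_\gamma d_\gamma.\]
Hence all $d_\gamma$ vanish. For each block, fix four generators that meet it and no other block, and call them its \emph{own} generators. At most one further generator $u^*$ remains.

\medskip\noindent\textbf{If $u^*$ does not meet $\gamma$, then $u^*$ is used in $x_\gamma$.}
Let $\gamma$ be a block that is met by its own generators only. Let $i<j$ be the special rows other than its type, let $\rho$ be the second row of $\gamma$, and put
\[\varphi(u):=u(\rho)-u(i)-u(j).\]
Then $\varphi(b_{\gamma,t})=0$ for all $t$, whereas $\varphi(x_\gamma)=-1$. We show that $\varphi\ge0$ on the own generators of $\gamma$. By Lemma~\ref{lem:basic}(ii), their restrictions to $\gamma$ are, after scaling, either the four unit vectors or the four columns of $T$.

In the first case, let $u$ restrict to the unit vector of a row $\sigma$. There are two values of $t$ with $b_{\gamma,t}(\sigma)=1$, and for both of them $u$ is used in every column $x_\delta+b_{\gamma,t}$. Choose such a $t\ne1$, and choose $\delta$ of type $i$. This column vanishes in row $i$, so $u(i)=0$. Choosing $t\ne2$ and $\delta$ of type $j$ gives $u(j)=0$. Hence $\varphi(u)\ge0$.

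In the second case, let $u$ agree with $b_{\gamma,t}$ on $\gamma$. The other three own generators are nonzero in rows where $x_\delta+b_{\gamma,t}$ vanishes. So $u$ has coefficient $1$ in this column, for every $\delta\ne\gamma$. Choosing $\delta$ of type $i$ and of type $j$ gives $u(i)\le b_{\gamma,t}(i)$ and $u(j)\le b_{\gamma,t}(j)$. Hence $\varphi(u)\ge\varphi(b_{\gamma,t})=0$.

Since $\varphi(x_\gamma)<0$, the column $x_\gamma$ uses a generator other than the own generators of $\gamma$. It cannot use a generator that meets another block. So $u^*$ exists and is used in $x_\gamma$.

\medskip\noindent\textbf{There is no room for $u^*$.}
The generator $u^*$, if it exists, meets at most two blocks. So for every type $k$, some block $\gamma$ of type $k$ is met by its own generators only. By the previous step, $u^*$ exists and is used in $x_\gamma$. As $u^*$ does not meet $\gamma$, its support lies in $\{1,2,3\}\setminus\{k\}$. This holds for $k=1,2,3$, so $u^*=0$, which is a contradiction.
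\end{proof}

\paragraph*{Conclusion of proof}
\begin{proof}[\bf Proof of Theorem~\ref{thm:prod}]
The matrix $M^\star$ has $m=39$ rows and $n=297$ columns, so $2n+42m=2232$. Put $P:=P(M^\star)$. Theorem~\ref{thm:univ} and Lemmas~\ref{lem:upper} and~\ref{lem:lower} give
\[\xc(P)=2232+38=2270,\]
while Proposition~\ref{prp:prod} and Lemma~\ref{lem:upper} give
\[\xc(P\times P)\le2\cdot2232+75=4539.\qedhere\]
\end{proof}

\end{document}
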